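# Chromatic Artin–Swan induction and characters of representations over Morava E-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Swan induction conjecture of Clausen–Mathew–Naumann–Noel for Morava E-theory at all primes and heights. We find the optimal rational induction theorem for the K-theory of twisted group rings over ring spectra, both in general and at each chromatic height. We prove a chromatic form of Oliver's theorem on Euler characteristics of fixed point sets. Finally, we compute the representation ring of every finite group over Morava E-theory, rationally and modulo nilpotents.

## 1. Introduction

Let a finite group $G$ act on a ring $R$. Extending work of Dress and Kuku, Brazelton [Br] showed that, when $|G|$ is invertible, the groups $K_i(R_\theta[H])$ form the homotopy Mackey functors of equivariant algebraic K-theory. The main use of a Mackey functor is induction: one wants the smallest family of subgroups that determines its value at $G$. For discrete rings, the rational answer is the family of cyclic subgroups [Sw, Dr]. We answer this question for ring spectra, with no invertibility assumption.

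Let $\mathcal C$ be a small idempotent-complete stable ∞-category with a $G$-action. There are two Mackey functors, $H\mapsto K_i(\mathcal C_{hH})$ and $H\mapsto K_i(\mathcal C^{hH})$; see [CMNN, §2]. For $\mathcal C=\mathrm{Perf}(R)$ the first is $K_i(R_\theta[H])$. If the category and the action are linear over an $\mathbb E_\infty$-ring $R$, both are modules over the Swan rings
$$\mathrm{Rep}(H,R)=K_0\big(\mathrm{Fun}(BH,\mathrm{Perf}(R))\big).$$
Following [CMNN], *$R$-based Swan induction holds for a family $\mathcal F$* if $\mathrm{Rep}(G,R)_{\mathbb Q}$ is spanned by classes induced from subgroups in $\mathcal F$.

Fix a prime $p$ and put $\Gamma_n=\widehat{\mathbb Z}\times\mathbb Z_p^n$. We use three classes of finite groups.

- $\mathcal A_{p,n}$ consists of the finite quotients of $\Gamma_n$. These are the abelian groups of $p$-rank at most $n+1$ whose prime-to-$p$ part is cyclic.
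- $\mathcal A=\bigcup_{p,n}\mathcal A_{p,n}$ consists of the abelian groups with at most one noncyclic Sylow subgroup.
- $\mathcal P_{p,n}$ consists of the groups with a chain $1=H_0\trianglelefteq\dots\trianglelefteq H_{n+1}=G$ in which all quotients are cyclic and $H_n$ is a $p$-group.

### Previous results

Clausen, Mathew, Naumann and Noel [CMNN, Theorem E] proved Swan induction in three cases:

- for the abelian subgroups, when $R$ receives an $\mathbb E_1$-map from $MU$;
- for the abelian subgroups of rank at most 2, when $R=KU$;
- for $\mathcal A_{2,n}$, when $R$ is Morava E-theory $E_n$ at the prime 2.

They conjectured that $E_n$-based Swan induction holds for $\mathcal A_{p,n}$ at every prime [CMNN, Conjecture 7.22]. To my knowledge this was open for all odd $p$ and $n\ge2$. They also proposed that classes in $\mathrm{Rep}(G,KU)$, and their analogues at higher heights, should be determined by characters on commuting tuples. They note that very few Swan rings are known. The height one case was first studied by Treumann and Mathew [Tr].

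For arbitrary coefficients, Oliver's contractible $G$-complexes [Ol] give rational induction from the groups that have a normal subgroup of prime power order with cyclic quotient.

### New results

Write $L_n^f$ for the $p$-local finite localization. A stable category is *$L_n^f$-local* if its mapping spectra are. Set $K(0)=H\mathbb Q$.

**Theorem A.** *Let $R$ be a complex orientable $L_n^f$-local $\mathbb E_\infty$-ring, for example $E_n$. For every finite group, $R$-based Swan induction holds for the subgroups in $\mathcal A_{p,n}$. For $R=E_n$, no group can be removed from $\mathcal A_{p,n}$.*

**Theorem B.** *For every $\mathcal C$ with a $G$-action and every $i\in\mathbb Z$, induction gives an isomorphism*
$$\operatorname*{colim}_{G/H,\ H\in\mathcal A}K_i(\mathcal C_{hH})_{\mathbb Q}\xrightarrow{\ \cong\ }K_i(\mathcal C_{hG})_{\mathbb Q}.$$
*If $\mathcal C$ is $L_n^f$-local, one may replace $\mathcal A$ by $\mathcal A_{p,n}$. Both classes are optimal: for $G\in\mathcal A_{p,n}$, the group $K_0(K(n)[G])_{\mathbb Q}$ is not spanned by classes induced from proper subgroups.*

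**Theorem C.** *There is a finite pointed $G$-CW complex $X$ with $\widetilde{K(n)}_*X=0$ and $\widetilde\chi(X^G)\ne0$ if and only if $G\notin\mathcal P_{p,n}$.*

The group $SL_{n+1}(\mathbb Z_p)$ acts on $\Gamma_n$ through its pro-$p$ factor $\mathbb Z_p^{n+1}$. The character in the next theorem is defined in §6.

**Theorem D.** *Let $n\ge1$ and let $E_n$ have residue field $\overline{\mathbb F}_p$. For every finite group $G$, the character induces a ring isomorphism*
$$\big(\mathrm{Rep}(G,E_n)\otimes\overline{\mathbb Q}\big)/\text{nilpotents}\ \cong\ \Big\{\text{functions }G\backslash\mathrm{Hom}(\Gamma_n,G)/SL_{n+1}(\mathbb Z_p)\to\overline{\mathbb Q}\Big\}.$$

By [CMNN, Theorem F], Theorem A has a descent consequence. For any $E_n$-linear action on $\mathcal C$, the map
$$K(\mathcal C^{hG})\to\lim_{G/H,\ H\in\mathcal A_{p,n}}K(\mathcal C^{hH})$$
is an equivalence after every telescopic localization. Theorem C also implies that every $L_n^f$-local $\mathbb E_\infty$-ring satisfies Swan induction for $\mathcal P_{p,n}$.

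The existence part of Theorem C for nonabelian $G$ uses the recent preprint [BHLM]. Theorems A, B and D do not depend on it. I do not determine whether the nilradical in Theorem D is zero.

### Method

There are two main ideas. First, a compact equivariant object sees only a finite skeleton of $BG$, and on that skeleton a multiple of any flat bundle is trivial. This gives abelian induction with no orientation hypothesis.

Second, abelian induction forces a ring homomorphism out of a Grothendieck ring to behave like a count of lifts of group homomorphisms. A Heisenberg-type extension of $C_p^r$ has roughly $p^{r^2/2}$ lifts, while the Morava K-theory of its kernel has dimension only $p^{n(r+1)}$. For large $r$ this is a contradiction.

The use of idempotents to turn a dimension bound into a vanishing statement goes back to Jeff Smith, and Kuhn and Lloyd [KL] applied it to fixed point theory. We use the Steinberg summands of Mitchell and Priddy [MP], whose Morava K-theory was studied by Welcher.

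## 2. Preliminaries

The rational Burnside ring $A(G)_{\mathbb Q}$ is a product of copies of $\mathbb Q$, via the marks $S\mapsto|S^H|$. Its primitive idempotents are [Gl]
$$e_H^G=\frac1{|N_GH|}\sum_{K\le H}|K|\,\mu(K,H)\,[G/K],\tag{1}$$
where $\mu$ is the Möbius function of the subgroup lattice. Write $e_G=e_G^G$.

We use the following standard facts about a Mackey functor $V$ of rational vector spaces [Dr, TW]. The idempotent $e_G$ kills every class induced from a proper subgroup, and
$$e_H^G\,v=\frac1{[N_GH:H]}\,\mathrm{ind}_H^G(e_H\,\mathrm{res}^G_Hv).\tag{2}$$
Restriction identifies $e_H^GV(G)$ with $(e_HV(H))^{N_GH}$. If $e_HV(H)=0$ for all subgroups $H$ outside a family $\mathcal F$, then $\operatorname{colim}_{G/H,\,H\in\mathcal F}V(H)\to V(G)$ is an isomorphism. So the induction theorems amount to showing that $e_G$ acts by zero for the appropriate groups $G$.

K-theory is nonconnective. The category $\mathcal C_{hG}$ consists of the compact objects of $\mathrm{Ind}(\mathcal C)^{hG}$. The latter category is tensored over spectra with $G$-action, and $[G/H]$ acts on $K_*(\mathcal C_{hG})$ by the functor $G/H_+\otimes-$.

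A *finite $G$-spectrum* is a genuine $G$-spectrum built from finitely many cells $\Sigma^iG/H_+$. Counting cells with signs gives a class $[X]\in A(G)$, and $e_G[X]=\chi(\Phi^GX)e_G$. Additivity of K-theory gives the following.

**Lemma 2.1.** *Let $X$ be a finite $G$-spectrum with $\chi(\Phi^GX)\neq0$. If $X\otimes c=0$ for all $c\in\mathcal C$, then $e_GK_*(\mathcal C_{hG})_{\mathbb Q}=0$. If the underlying spectrum of $X\otimes R$ is zero, then $e_G=0$ in $\mathrm{Rep}(G,R)_{\mathbb Q}$.* ∎

These hypotheses are preserved by inflating $X$ along a surjection of groups.

**Lemma 2.2.** *If $G$ surjects onto $C_\ell^2$ for a prime $\ell$, there is a finite $G$-spectrum $X_\ell$ with $\chi(\Phi^GX_\ell)=\ell$ whose underlying spectrum is $\ell$-power torsion.*

*Proof.* We may take $G=C_\ell^2$. There is an isomorphism of permutation modules
$$\bigoplus_{|H|=\ell}\mathbb Z[1/\ell][G/H]\cong\mathbb Z[1/\ell][G]\oplus\mathbb Z[1/\ell]^{\ell}.$$
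Multiply it by a power of $\ell$ to make it integral. A map of integral permutation modules is a linear combination of spans of $G$-sets, so it is realized by a stable $G$-map. Let $X_\ell$ be the cofiber. ∎

## 3. Abelian induction with arbitrary coefficients

For a $U(m)$-space $Z$ and a homomorphism $\rho:G\to U(m)$, let $Z_\rho$ be the resulting $G$-space. Let $Z_{\rm triv}$ be $Z$ with the trivial action.

**Lemma 3.1.** *Let $M\in\mathcal C_{hG}$ and let $V$ be a unitary representation of $G$ of dimension $d\geq 1$. There is a $k\ge1$ such that, for $\rho=V^{\oplus k}$ and every $U(kd)$-space $Z$,*
$$(Z_\rho)_+\otimes M\simeq(Z_{\rm triv})_+\otimes M\quad\text{in }\mathrm{Ind}(\mathcal C)^{hG}.$$

*Proof.* Choose a model of $EG$ with finite skeleta $Y_j$. We have $M\simeq\operatorname{colim}_jY_{j+}\otimes M$. Since $M$ is compact, some projection $Y_{j+}\otimes M\to M$ has a section. Put $Y=Y_{j+1}$, and let $s:M\to Y_+\otimes M$ be this section followed by the inclusion. The inclusion $Y_j\to Y$ is nonequivariantly null-homotopic. Hence the underlying map of $s$ is homotopic to the map given by a point $y_0\in Y$.

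The bundle $Y\times_GV$ over the finite complex $Y/G$ is pulled back from $BG$, so its rational Chern classes vanish. Its reduced K-theory class is therefore torsion. A suitable multiple $Y\times_GV^{\oplus k}$ is stably trivial and in the stable range, hence trivial. A trivialization is a map $u:Y\to U(kd)$ with $u(gy)=\rho(g)u(y)$.

The formula $(z,y)\mapsto u(y)z$ defines a $G$-map $Z_{\rm triv}\times Y\to Z_\rho$. Consider the composite
$$(Z_{\rm triv})_+\otimes M\xrightarrow{1\otimes s}(Z_{\rm triv}\times Y)_+\otimes M\longrightarrow(Z_\rho)_+\otimes M.$$
Its underlying map is induced by the homeomorphism $u(y_0)$. The forgetful functor is conservative, so the composite is an equivalence. ∎

The next proof adapts the use of complex orientations in [HKR, CMNN], with Lemma 3.1 in place of the orientation.

**Proposition 3.2.** *If $G$ is nonabelian, then $e_GK_i(\mathcal C_{hG})_{\mathbb Q}=0$ for all $\mathcal C$ and all $i$.*

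*Proof.* First let $i=0$. Choose an irreducible $V$ of dimension $d>1$, and apply Lemma 3.1 with $Z=\mathbb{CP}^{kd-1}$. This gives $[Z_\rho][M]=kd\,[M]$. The representation $V^{\oplus k}$ has no invariant line, so $e_G[Z_\rho]=0$. Thus $e_G[M]=0$.

For general $i$, we use that every localizing motive is the motive of a small stable category [RSW]. Choose $\mathcal B$ whose motive is the $(-i)$-fold suspension of the unit. Then $K_i(\mathcal D)\cong K_0(\mathcal D\otimes\mathcal B)$ naturally in $\mathcal D$. Since $\mathcal C_{hG}\otimes\mathcal B=(\mathcal C\otimes\mathcal B)_{hG}$, the case $i=0$ applies. ∎

## 4. The rank bound

### 4.1. An annihilator ideal

Fix $n\ge1$. Let $\mathbb 1$ be the unit of the category $\mathrm{Sp}_{T(n)}$ of $T(n)$-local spectra, and write $\mathbb 1[Z]=L_{T(n)}\Sigma^\infty_+Z$. We need two known facts.

- In $\mathrm{Sp}_{T(n)}$, and in every presentable module category over it, the norm from homotopy orbits to homotopy fixed points of a finite group is an equivalence [Ku, CSY]. In particular, these homotopy orbits preserve dualizable objects of $\mathrm{Sp}_{T(n)}$.
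- A dualizable $K(n)$-acyclic object of $\mathrm{Sp}_{T(n)}$ is zero. Indeed, its endomorphism ring is $K(n)$-acyclic, hence $T(n)$-acyclic by the nilpotence theorem [HS].

Define the commutative ring
$$\mathcal T(G)=K_0\big(\mathrm{Fun}(BG,\mathrm{Sp}_{T(n)}^{\rm dual})\big)_{\mathbb Q}.$$
A homomorphism $q:\widetilde G\to G$ induces $q_!:\mathcal T(\widetilde G)\to\mathcal T(G)$ by left Kan extension. For an injection this is induction. For a surjection it is homotopy orbits under the kernel. Let $b$ be the class of $\mathbb 1[BC_p]$ with trivial action.

Put $\mathcal C^{(n)}=\mathcal C\otimes\mathrm{Sp}_{T(n)}^\omega$, where $\omega$ denotes compact objects. Tensoring with a dualizable object preserves compactness, so $\mathcal T(G)$ acts on $K_0(\mathcal C^{(n)}_{hG})_{\mathbb Q}$. Let $I(G)\subset\mathcal T(G)$ be the ideal of elements that act by zero for *every* $\mathcal C$ with a $G$-action.

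**Lemma 4.1.**

1. *If $H\le G$ is nonabelian, then $e_H^G\in I(G)$.*
2. *If $q:\widetilde G\to G$ is surjective, then $q_!I(\widetilde G)\subset I(G)$.*
3. *Let $q:A\to G$ be a surjection of abelian groups with kernel $C_p^j$. Then $q_!1\equiv b^j\pmod{I(G)}$.*

*Proof.* Part 1 follows from Proposition 3.2 and (2).

For part 2, let $\mathcal D=\mathrm{Ind}(\mathcal C^{(n)})$, with $\widetilde G$ acting through $q$. The functor $q^*:\mathcal D^{hG}\to\mathcal D^{h\widetilde G}$ has a left adjoint $q_!$ and a right adjoint $q_*$. The functor $q^*$ preserves colimits, and so does $q_*$ by the norm equivalence. Hence $q_!$ and $q^*$ preserve compact objects. The projection formula gives $(q_!x)[M]=q_!(x\,[q^*M])$, which vanishes for $x\in I(\widetilde G)$.

For part 3, note that $A$ is a fiber product over $G$ of $j$ abelian extensions with kernel $C_p$. By the Künneth formula we may take $j=1$. Extend a faithful character of the kernel to $\psi:A\to S^1$, and write $\psi^p=\eta\circ q$. Then $(q,\psi)$ identifies $A$ with the kernel of
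$$G\times S^1\to S^1,\qquad(g,z)\mapsto\eta(g)z^{-p}.$$

Let $Z=S(\mathbb C^k)\times_{S^1}ES^1$, where $z\in S^1$ acts on $\mathbb C^k$ by $z^{-p}$. This is a $U(k)$-space. Put $\rho=\eta^{\oplus k}$. The cells of $\mathbb{CP}^{k-1}$ lift to a $(G\times S^1)$-cell structure on $S(\mathbb C^k)$, with cells $(G\times S^1)/A\times D^{2i}$ for $0\le i<k$. The $G$-space $((G\times S^1)/A)_{hS^1}$ is the fiber of $BA\to BG$. So $\mathbb 1[Z_\rho]$ is dualizable and has class $k\,q_!1$.

The same argument with $\eta$ trivial shows that $\mathbb 1[Z_{\rm triv}]$ has class $kb$. Given $M$, choose $k$ as in Lemma 3.1. Then $k(q_!1-b)[M]=0$. ∎

The central result of the paper is the following.

**Theorem 4.2.** *If $G=C_p^r$ and $r\ge n+2$, then $e_G\in I(G)$.*

In §§4.2–4.3, let $G=C_p^r$, for any $r$, and suppose that $e_G\notin I(G)$. A nonzero idempotent is not nilpotent. So there is a ring homomorphism $\phi$ from $\mathcal T(G)$ to a field of characteristic zero with
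$$\phi(I(G))=0,\qquad\phi(e_G)=1.$$
It kills all classes induced from proper subgroups. Put $\beta=\phi(b)$.

### 4.2. Counting lifts

For $s\ge r$, let $\gamma_s:\Gamma_s\to\mathbb Z_p^{s+1}\to\mathbb Z_p^r\to G$ be the standard projection.

**Lemma 4.3.** *Let $q:\widetilde G\to G$ be a surjection whose kernel $N$ has elementary abelian Sylow $p$-subgroups. There is a polynomial $f\in\mathbb Q[x]$ with $\phi(q_!1)=f(\beta)$ and*
$$f(p^s)=\frac{\#\{\text{lifts of }\gamma_s\text{ to }\widetilde G\}}{|N|}\qquad\text{for all }s\ge r.$$

*Proof.* Sum the idempotents $e_H^{\widetilde G}$ over the conjugacy classes of abelian subgroups. By (1), the result has the form $\epsilon=\sum_Ac_A[\widetilde G/A]$ with every $A$ abelian. Parts 1 and 2 of Lemma 4.1 give $\phi(q_!1)=\phi(q_!\epsilon)$.

If $q(A)\ne G$, then $q_![\widetilde G/A]$ is induced from a proper subgroup, so $\phi$ kills it. Suppose $q(A)=G$, and let $j(A)$ be the $p$-rank of $A\cap N$. The prime-to-$p$ part of $A$ is a direct factor contained in $N$, and its classifying space is $p$-locally acyclic. Part 3 of Lemma 4.1 therefore gives $\phi(q_![\widetilde G/A])=\beta^{j(A)}$. Thus $\phi(q_!1)=f(\beta)$ for
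$$f(x)=\sum_{q(A)=G}c_Ax^{j(A)}.$$

Every lift $\widetilde\gamma$ has abelian image, at which $\epsilon$ has mark 1. So the number of lifts is
$$\sum_Ac_A\sum_{\widetilde\gamma}\big|(\widetilde G/A)^{\mathrm{im}\,\widetilde\gamma}\big|=\sum_Ac_A\sum_{gA\in\widetilde G/A}\#\{\text{lifts with image in }gAg^{-1}\}.$$
Only subgroups with $q(A)=G$ contribute. For these, lifts into $gAg^{-1}$ exist, because $\Gamma_s$ is a projective profinite abelian group. Their number is $|\mathrm{Hom}(\Gamma_s,A\cap N)|=|A\cap N|\,p^{sj(A)}$. Since $[\widetilde G:A]=|N|/|A\cap N|$, the total is $|N|f(p^s)$. ∎

### 4.3. Steinberg summands

**Lemma 4.4.** *Let $U$ be a finite $\mathbb F_p[G]$-module, and put $h^i=\dim H^i(\mathbb Z_p^r;U)$. Then*
$$t:=p^{h^1-rh^0}\beta^{h^0}\ \in\ \{1,p,\dots,p^{d}\},\qquad\text{where } d=n\dim U.$$

*Proof.* For $k\ge1$, put $J=GL_k(\mathbb F_p)$ and $N_k=U\otimes\mathbb F_p^k$. For $g\in J$, let $\nu(g)$ be the dimension of its fixed space in $\mathbb F_p^k$. The dualizable object $Y=\mathbb 1[BN_k]$ has an action of $G\times J$.

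Let $P$ be a finitely generated projective right $\mathbb Z_{(p)}[J]$-module. An idempotent matrix defining $P$ splits off a summand $Y(P)$ of a finite sum of copies of $Y$. This is a dualizable object with $G$-action, and it is additive in $P$. For a subgroup $C$ of order prime to $p$, the module $P=\mathbb Z_{(p)}[C\backslash J]$ gives $Y(P)=Y_{hC}$. Define
$$m_P(x)=\frac1{|J|}\sum_{g\in J}\mathrm{tr}(g\mid P)\,x^{\nu(g)}.$$

*Step 1. We prove that*
$$\phi[Y(P)]=m_P(t),\qquad\dim_{K(n)_*}K(n)_*Y(P)=m_P(p^d).\tag{3}$$

Projective $\mathbb Z_{(p)}[J]$-modules are determined by their characters, and these characters vanish on elements of order divisible by $p$ [Sw]. By the proof of Artin's induction theorem, $K_0(\mathbb Z_{(p)}[J])_{\mathbb Q}$ is therefore spanned by the modules $\mathbb Z_{(p)}[C\backslash J]$ with $C$ cyclic of order prime to $p$. So it suffices to treat these modules. For them, $m_P(x)=|C|^{-1}\sum_{c\in C}x^{\nu(c)}$.

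We have $[Y_{hC}]=q_!1$ for the projection $q:N_k\rtimes(G\times C)\to G$. A lift of $\gamma_s$ consists of an element $c\in C=\mathrm{Hom}(\Gamma_s,C)$ and a continuous 1-cocycle for the resulting action of $\Gamma_s$ on $N_k$. Taking invariants under the prime-to-$p$ part of $\Gamma_s$ gives
$$H^*(\Gamma_s;N_k)=H^*(\mathbb Z_p^{s+1};U)^{\oplus\nu(c)}.$$
By the Künneth formula, $H^0(\mathbb Z_p^{s+1};U)$ has dimension $h^0$, and $H^1(\mathbb Z_p^{s+1};U)$ has dimension $h^1+(s+1-r)h^0$. Hence
$$\frac{|Z^1(\Gamma_s;N_k)|}{|N_k|}=\frac{|H^1(\Gamma_s;N_k)|}{|H^0(\Gamma_s;N_k)|}=\big(p^{h^1-rh^0}(p^s)^{h^0}\big)^{\nu(c)}.$$
This holds for all $s\ge r$. So the polynomial in Lemma 4.3 is $m_P(p^{h^1-rh^0}x^{h^0})$, which proves the first formula.

The Morava K-theory of $B(N_k\rtimes C)$ is a summand of that of $BN_k$, so it is even. By [HKR, Theorem B], its dimension is the number of conjugacy classes of commuting $n$-tuples of elements of $p$-power order. This number is $|N_k^n/C|=m_P(p^d)$, which proves the second formula.

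*Step 2. We compute $m_P$ for the Steinberg module.*

The Steinberg module $\mathrm{St}_k$ is projective over $\mathbb Z_{(p)}[J]$. We claim that
$$m_{\mathrm{St}_k}=\ell_k+\ell_{k-1},\qquad\text{where }\ \ell_j(x)=\prod_{i=1}^j\frac{x-p^{i-1}}{p^i-1}.\tag{4}$$

It suffices to check this at $x=p^e$ for $e\ge k$. There the left side is the multiplicity of $\mathrm{St}_k$ in the permutation representation on $\mathrm{Hom}(\mathbb F_p^e,\mathbb F_p^k)$. Orbits of maps are classified by their kernels, so the maps of rank $j$ form $\binom ej_p$ orbits. Each has stabilizer $V_j\rtimes GL_{k-j}(\mathbb F_p)$, where $V_j$ is the unipotent radical of the stabilizer of a $j$-dimensional subspace.

In characteristic zero, $\mathrm{St}_k^{V_j}\cong\mathrm{St}_j\otimes\mathrm{St}_{k-j}$. Also $\mathrm{St}_j$ is irreducible of dimension $p^{\binom j2}$, and it is trivial exactly when $j\le1$ [DM, Chapter 9]. So only $j=k$ and $j=k-1$ contribute. Each contributes $p^{\binom j2}\binom ej_p=\ell_j(p^e)$. This proves (4).

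*Step 3. Conclusion.*

For every $k\ge d+2$, formula (4) gives $m_{\mathrm{St}_k}(p^d)=0$. By (3), the dualizable object $Y(\mathrm{St}_k)$ is $K(n)$-acyclic, so it is zero. Applying $\phi$ gives
$$0=\ell_k(t)+\ell_{k-1}(t)=\ell_{k-1}(t)\,\frac{t-p^{k-1}+p^k-1}{p^k-1}\qquad(k\ge d+2).$$
Suppose $\ell_{d+1}(t)\ne0$. Then $\ell_{d+2}(t)=-\ell_{d+1}(t)$ is also nonzero. So $t=1+p^{k-1}-p^k$ for both $k=d+2$ and $k=d+3$, which is impossible. Hence $\ell_{d+1}(t)=0$, as required. ∎

### 4.4. Proof of Theorem 4.2

Suppose that $e_G\notin I(G)$ for $G=C_p^r$, and choose $\phi$ as above. Lemma 4.4 for the trivial module $U=\mathbb F_p$ gives
$$\beta\in\{1,p,\dots,p^n\}.\tag{5}$$

Next let $U$ be the module of affine functions $G\to\mathbb F_p$, with $G$ acting by translation. It has dimension $r+1$, and $h^0=1$. It is an extension of the trivial module $G^*=\mathrm{Hom}(G,\mathbb F_p)$ by $\mathbb F_p$. The exact sequence
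$$H^1(\mathbb Z_p^r;U)\to H^1(\mathbb Z_p^r;G^*)\to H^2(\mathbb Z_p^r;\mathbb F_p)$$
shows that $h^1\ge r^2-\binom r2=r+\binom r2$. By (5), $t=p^{h^1-r}\beta\ge p^{\binom r2}$. Lemma 4.4 now gives
$$\binom r2\le n(r+1).$$
Thus only finitely many $r$ satisfy $e_{C_p^r}\notin I(C_p^r)$.

Take the largest such $r$, and let $q:G\times C_p\to G$ be the projection. By maximality, $e_{G\times C_p}\in I(G\times C_p)$. Hence $\phi(q_!e_{G\times C_p})=0$ by Lemma 4.1.

Expand this idempotent using (1). The subgroups that surject onto $G$ are the whole group and the $p^r$ graphs of homomorphisms $G\to C_p$. The whole group has coefficient 1, and each graph has coefficient $-1/p$. Therefore
$$0=\phi(q_!e_{G\times C_p})=\beta-p^{r-1}.$$
By (5), $r\le n+1$. ∎

**Corollary 4.5.** *Let $n\ge0$ and let $G=C_p^r$ with $r\ge n+2$. If $\mathcal C$ is $L_n^f$-local, then $e_GK_0(\mathcal C_{hG})_{\mathbb Q}=0$.*

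*Proof.* Filter the finite $p$-local spectra by type. Up to idempotent completion, the successive Verdier quotients are $\mathrm{Perf}(\mathbb Q)$ and the categories $\mathrm{Sp}^\omega_{T(m)}$ for $m\geq 1$. Tensoring with $\mathcal C_{hG}$ gives a finite filtration of $\mathcal C_{hG}$. Its quotients are $(\mathcal C\otimes\mathrm{Perf}(\mathbb Q))_{hG}$ and $\mathcal C^{(m)}_{hG}$ for $1\le m\le n$.

The functor $e_GK_0(-)_{\mathbb Q}$ vanishes on the first quotient by Lemmas 2.1 and 2.2. It vanishes on the others by Theorem 4.2. The localization sequences are $A(G)$-linear, and multiplication by an idempotent is exact. The result follows. ∎

## 5. Finite complexes and the induction theorems

The *type function* of a compact $p$-local $G$-spectrum $F$ is $H\mapsto\mathrm{type}(\Phi^HF)$. We use two results about it.

- **Abelian groups** [B+, Theorem 1.3]. A function $\tau$ is a type function if and only if $\tau(H)\le\tau(K)+\mathrm{rk}_p(K/H)$ whenever $H\le K$ and $K/H$ is a $p$-group.
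- **All finite groups** [BHLM, Theorem 1.3]. A conjugation-invariant function $\tau$ is a type function if and only if $\tau(H)\le\tau(K)+1$ whenever $H\trianglelefteq K$ and $K/H$ is a cyclic $p$-group.

Set $L_{-1}^f\mathbb S=0$.

**Lemma 5.1.** *Let $\tau$ be a finite-valued type function for $G$ with $\tau(1)=n+1$. Suppose that for every normal subgroup $H$,*
$$e_{G/H}\,K_0\big(L^f_{\tau(H)-1}\mathbb S[G/H]\big)_{\mathbb Q}=0.$$
*Then there is a $K(n)$-acyclic finite pointed $G$-CW complex $X$ with $\widetilde\chi(X^G)\ne0$.*

*Proof.* Let $F$ realize $\tau$, and let $\mathcal I$ be the thick tensor ideal that it generates in $\mathrm{Sp}^\omega_{G,(p)}$. Let $L$ be the finite localization of the $p$-local $G$-sphere away from $\mathcal I$. The idempotent completion of $\mathrm{Sp}^\omega_{G,(p)}/\mathcal I$ is the category $\mathcal Q$ of compact $L$-modules. Geometric fixed points commute with finite localization [BS, §5], so $\Phi^HL=L^f_{\tau(H)-1}\mathbb S$.

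List representatives $H_1,H_2,\dots$ of the conjugacy classes of subgroups in order of increasing size. Let $\mathcal F_j$ be the family formed by the first $j$ classes. Let $\mathcal Q_j$ be the thick subcategory generated by the modules $L\otimes G/H_{i+}$ with $i\le j$. It is closed under tensoring with finite $G$-sets.

Put $H=H_j$ and $W=N_GH/H$. The quotient $\mathcal Q_j/\mathcal Q_{j-1}$ is generated by $L\otimes G/H_+$. In this quotient, the generator has endomorphism spectrum
$$(\widetilde E\mathcal F_{j-1}\otimes L\otimes G/H_+)^H\simeq\Phi^HL\otimes W_+.$$
So $\Phi^H$, with its residual $W$-action, identifies the idempotent completion of the quotient with $\mathrm{Perf}(\Phi^HL[W])$.

Under this identification, a $G$-set $S$ acts as the $W$-set $S^H$. Comparing marks shows that $e_G$ acts as zero if $H$ is not normal, and as $e_{G/H}$ if $H$ is normal. The hypothesis and the localization sequences now give $e_GK_0(\mathcal Q)_{\mathbb Q}=0$.

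Hence some nonzero multiple $ae_G\in A(G)$ maps to zero in $K_0(\mathcal Q)$. By localization, its image in $K_0(\mathrm{Sp}^\omega_{G,(p)})$ is the class of an object $X'\in\mathcal I$. The underlying spectrum of $X'$ is $K(n)$-acyclic, and $\chi(\Phi^GX')=a$.

The $p$-localizations of finite $G$-spectra form a dense triangulated subcategory. By Thomason [Th], an object belongs to a dense triangulated subcategory exactly when its class comes from the $K_0$ of that subcategory. So $X'$ is the $p$-localization of a finite $G$-spectrum. After suspension by a large complex representation, that finite $G$-spectrum is the suspension spectrum of the required complex. ∎

**Proposition 5.2.** *If $G$ surjects onto $C_p^{n+2}$, there is a $K(n)$-acyclic finite pointed $G$-CW complex $X$ with $\widetilde\chi(X^G)\ne0$.*

*Proof.* We may take $G=C_p^{n+2}$. By [B+], $\tau(H)=\max(n+1-\mathrm{rk}\,H,0)$ is a type function. If $\tau(H)>0$, then $G/H$ has rank $(\tau(H)-1)+2$. Corollary 4.5 therefore verifies the hypothesis of Lemma 5.1. ∎

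### Proof of Theorems A and B

*Nonabelian groups.* Proposition 3.2 treats $K_i(\mathcal C_{hG})$. For the Swan ring we recall the orientation argument. Let $V$ be irreducible of dimension $d>1$. The powers of the Euler class of the tautological bundle on $\mathbb P(V)_{hG}$ give an equivariant equivalence
$$\bigoplus_{i=0}^{d-1}\Sigma^{-2i}R\simeq R^{\mathbb P(V)}.$$
So $[\mathbb P(V)]=d$ in $\mathrm{Rep}(G,R)$. Multiplying by $e_G$ gives $e_G=0$.

*Abelian groups outside $\mathcal A_{p,n}$.* Such a group surjects onto $C_p^{n+2}$, or onto $C_\ell^2$ for a prime $\ell\ne p$. Proposition 5.2 or Lemma 2.2 gives a $K(n)$-acyclic finite $G$-spectrum $X$ with $\chi(\Phi^GX)\ne0$. Tensoring with $X$ kills every $L_n^f$-local object, so Lemma 2.1 applies.

*Abelian groups outside $\mathcal A$.* Such a group surjects onto $C_\ell^2$ and onto $C_{\ell'}^2$ for two distinct primes. The underlying spectrum of $X_\ell\otimes X_{\ell'}$ is zero. So Lemma 2.1 applies to every $\mathcal C$.

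*Optimality.* Let $G\in\mathcal A_{p,n}$. By Tate vanishing, the trivial module $K(n)$ is a compact $K(n)[G]$-module. For a perfect module $M$, let $\lambda(M)$ be the Euler characteristic of $\pi_*M_{hG}$ over $K(n)_*$. For a finite $G$-set $S$,
$$\lambda(K(n)[S])=\frac1{|G|}\sum_{\gamma:\Gamma_n\to G}|S^{\mathrm{im}\,\gamma}|,$$
because both sides equal $|H_p|^n$ for $S=G/H$. Here $H_p$ is the Sylow $p$-subgroup. Thus $|G|\,\lambda(e_G[K(n)])$ is the number of surjections $\Gamma_n\to G$, which is positive.

The same computation, using the Euler characteristic of $L_{K(n)}(M_{hG})$ over $E_n$, shows that $e_G\ne0$ in $\mathrm{Rep}(G,E_n)_{\mathbb Q}$. ∎

### Proof of Theorem C

Suppose that $G\in\mathcal P_{p,n}$ and that $X$ is $K(n)$-acyclic. By [B+], taking fixed points of a cyclic $p$-group lowers the type by at most one. So $X^{H_n}$ is rationally acyclic. The Lefschetz formula for a generator of $G/H_n$ gives $\widetilde\chi(X^G)=0$.

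Now suppose that $G\notin\mathcal P_{p,n}$. Let $c(H)$ be the least length of a subnormal chain from $1$ to $H$ whose quotients are cyclic $p$-groups. Put $c(H)=\infty$ if there is no such chain. By [BHLM], or by [B+] if $G$ is abelian, $\tau(H)=\max(n+1-c(H),0)$ is a type function.

Let $H$ be normal with $c(H)\le n$. Then $G/H\notin\mathcal A_{p,n-c(H)}$, since otherwise a shortest chain for $H$ would extend to show that $G\in\mathcal P_{p,n}$. The proof of Theorem B now verifies the hypothesis of Lemma 5.1. ∎

## 6. Characters

Let $E=E_n$ be as in Theorem D. Write $\Gamma=\Gamma_n$ and $\mathcal R(G)=\mathrm{Rep}(G,E)_{\mathbb Q}$.

The perfect $E$-modules are the dualizable $K(n)$-local $E$-modules [Ma, Proposition 10.11]. So $K(n)$-local Kan extension defines maps $q_!$ on $\mathcal R$, as in §4. Since $\pi_0E$ is regular local, $\mathcal R(1)=\mathbb Q$.

### 6.1. Definition of the character

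Let $\Omega$ be an algebraic closure of the fraction field of $\pi_0E$. Fix a trivialization of the $p$-divisible group of $E$ over $\Omega$. For $\alpha:\mathbb Z_p^n\to H$, [HKR] gives a natural ring homomorphism $\mathrm{ev}_\alpha:E^0(BH)\to\Omega$. It sends the class of an $H$-set $S$ to $|S^{\mathrm{im}\,\alpha}|$. For abelian $H$, these homomorphisms are jointly injective.

Write a homomorphism $\gamma:\Gamma\to G$ as a pair $(g,\alpha)$, where $g$ centralizes $H=\mathrm{im}\,\alpha$. For $M\in\mathrm{Fun}(BG,\mathrm{Perf}(E))$, the element $g$ is an automorphism of the dualizable object $M|_H$. Its categorical trace lies in $E^0(BH)$. Define
$$\mathrm{ch}_M(\gamma)=\mathrm{ev}_\alpha\big(\mathrm{tr}(g\mid M|_H)\big).$$
Traces are multiplicative, and they are additive in cofiber sequences [May]. So $\mathrm{ch}(\gamma):\mathcal R(G)\to\Omega$ is a ring homomorphism. It is natural in $G$ and depends only on the conjugacy class of $\gamma$. It sends a $G$-set $S$ to $|S^{\mathrm{im}\,\gamma}|$.

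For $m\ge1$, let $m_p$ be the $p$-part of $m$, and put
$$Q=\Gamma/m\Gamma,\qquad\Lambda=e_Q\mathcal R(Q).$$
The character of the projection $\Gamma\to Q$ restricts to a ring homomorphism $\iota:\Lambda\to\Omega$. If $\gamma$ factors through $Q$, then
$$\mathrm{ch}_x(\gamma)=\iota(e_Q\gamma^*x).\tag{6}$$

We will use a standard fact of commutative algebra. Suppose a finite group acts on a commutative ring. Then the ring is integral over its invariants, and two homomorphisms to an algebraically closed field that agree on the invariants are conjugate under the group.

### 6.2. The ring Λ

**Lemma 6.1.**

1. *If $|G|$ divides $m$, the map $\mathcal R(G)\to\prod_{\gamma:Q\to G}\Lambda$ given by $x\mapsto(e_Q\gamma^*x)_\gamma$ is injective.*
2. *We have $\Lambda^{\mathrm{Aut}(Q)}=\mathbb Q$. Hence $\Lambda$ is integral over $\mathbb Q$, and $\mathrm{Aut}(Q)$ acts transitively on $\mathrm{Hom}(\Lambda,\overline{\mathbb Q})$.*

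*Proof.* Let $H$ and $N$ be abelian, and let $\pi:H\times N\to H$ be the projection. Suppose that $y\in\mathcal R(H\times N)$ satisfies $e_A\,\mathrm{res}_Ay=0$ for all subgroups $A$ with $|A|>|H|$. Then
$$e_H\,\pi_!y=\frac1{|N|}\sum_{\sigma:H\to N}e_H\,(1,\sigma)^*y.\tag{7}$$
To see this, write $y=\sum_Ae_A^{H\times N}y$ and use (2). The terms with $\pi(A)\ne H$ are killed by $e_H\pi_!$. The remaining subgroups of order at most $|H|$ are the graphs.

For part 1, let $x\ne0$. Consider homomorphisms $f:H\to G$ such that $H$ is abelian of exponent dividing $m$ and $z=e_Hf^*x\ne0$. By (2) and Theorem A, such homomorphisms exist, and every such $H$ is a quotient of $Q$. Choose one with $|H|$ maximal.

By maximality, (7) applies to $N=C_m$ and $y=\pi^*f^*x$. The completed $E$-homology of $BC_m$ is even and free of rank $m_p^n$. So (7) reads $m_p^nz=(|H|/m)z$. Thus $|H|=m\,m_p^n=|Q|$, and $H\cong Q$.

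For part 2, let $x\in\Lambda$ be invariant. By Theorem A, (7) applies to $H=N=Q$ and $y=\mathrm{pr}_2^*x$. The class $\pi_!y$ is inflated from $\mathcal R(1)=\mathbb Q$. If $\sigma$ is not surjective, then $\sigma^*e_Q=0$, so $\sigma^*x=0$. The right side of (7) is therefore $|\mathrm{Aut}(Q)|\,x/|Q|$. Hence $x\in\mathbb Qe_Q$. ∎

**Lemma 6.2.** *The stabilizer of $\iota$ in $\mathrm{Aut}(Q)$ is $SL_{n+1}(\mathbb Z/m_p)$.*

*Proof.* Write $Q=Q_p\times C_{m'}$ with $m'$ prime to $p$. The ring $\pi_0E$ contains $1/m'$ and the $m'$-th roots of unity. So representations split into eigenspaces for $C_{m'}$, and
$$\Lambda=e_{Q_p}\mathcal R(Q_p)\otimes\mathbb Q(\mu_{m'}).$$
The group $\mathrm{Aut}(C_{m'})$ acts on the second factor as its Galois group. We may therefore assume that $m>1$ is a power of $p$.

*The stabilizer contains $SL_{n+1}$.* We have $L_{T(n+1)}K(E)\ne0$ by [Yu]. By the chromatic Nullstellensatz [BSY], there is an $\mathbb E_\infty$-map $K(E)\to E'$, where $E'$ is a Morava E-theory of height $n+1$ over an algebraically closed field. The natural ring homomorphisms
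$$\mathrm{Rep}(Q,E)\to K(E)^0(BQ)\to E'^0(BQ)$$
respect the maps from the Burnside ring. They give an $\mathrm{Aut}(Q)$-equivariant homomorphism
$$\Lambda\to e_Q\,E'^0(BQ)_{\mathbb Q}=D[1/p].$$
Here $D$ is Drinfeld's ring of full level $m$ structures at height $n+1$, which is a regular local domain; see [HKR, §6] and [St].

Since $\Lambda$ is integral over $\mathbb Q$, its image is a field algebraic over $\mathbb Q$. The elements of this field are locally constant functions on the geometric generic fiber of the level $m$ Lubin–Tate space. Strauch [St] proved that $GL_{n+1}(\mathbb Z/m)$ permutes the geometric components of this space through the determinant. Geometric components are unchanged by enlarging the base field, so this applies to $E'$.

Hence some homomorphism $\Lambda\to\overline{\mathbb Q}$ is fixed by $SL_{n+1}(\mathbb Z/m)$. This subgroup is normal and the action is transitive, so it fixes all of them.

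*The stabilizer is no larger.* It suffices to show that $\iota(\Lambda)$ contains a primitive $m$-th root of unity. Then $\Lambda$ has at least $|(\mathbb Z/m)^\times|$ homomorphisms to $\overline{\mathbb Q}$, and this number is the index of $SL_{n+1}(\mathbb Z/m)$.

By [HL, §5.3] and [BCSY], there is an infinite loop map $u:K(\mathbb Z/m,n)\to GL_1E$ with
$$E^0K(\mathbb Z/m,n)=\pi_0E[u]/(u^m-1).$$
Put $H=(\mathbb Z/m)^n$. Let $v\in E^0(BH)$ be the pullback of $u$ along the cup product map $BH\to K(\mathbb Z/m,n)$. The image of this map in Morava K-homology generates the target as an algebra [RW, HL]. The class $u^{m/p}$ defines an algebra homomorphism different from the augmentation, so the two differ on that image. Thus $v$ has order exactly $m$. Consequently some $\mathrm{ev}_\alpha(v)$ is a primitive $m$-th root of unity.

Let $\mathcal L$ be the rank one representation of $Q=\mathbb Z/m\times H$ classified by
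$$BQ\xrightarrow{\ \cup\ }K(\mathbb Z/m,n+1)\xrightarrow{Bu}BGL_1E.$$
Its restriction to $H$ is trivial. The generator $g$ of the first factor acts on this restriction by $v^{\pm1}$. So $\mathrm{ch}_{\mathcal L}(g,\alpha)=\mathrm{ev}_\alpha(v)^{\pm1}$. By (6), this value lies in $\iota(\Lambda)$. ∎

### 6.3. Proof of Theorem D

Take $m=|G|$. By Lemma 6.1, $\mathcal R(G)$ embeds in a finite product of copies of $\Lambda$, and this product is integral over $\mathbb Q$. Every homomorphism $\mathcal R(G)\to\overline{\mathbb Q}$ therefore extends to the product. By transitivity and (6), it equals $\mathrm{ch}(\gamma)$ for some $\gamma$.

So $\mathcal R(G)\otimes\overline{\mathbb Q}$ is integral over $\overline{\mathbb Q}$ and has finitely many maximal ideals. Its reduced quotient is the ring of functions on the set of distinct homomorphisms $\mathrm{ch}(\gamma)$. By Lemma 6.2, $\mathrm{ch}(\gamma)$ depends only on the orbit of $\gamma$ under $G\times SL_{n+1}(\mathbb Z_p)$. It remains to prove that it determines this orbit.

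Suppose that $\mathrm{ch}(\gamma)=\mathrm{ch}(\gamma')$. Evaluating on $G$-sets shows that the two images are conjugate, so we may assume both equal $A$. The two resulting homomorphisms on $e_A\mathcal R(A)$ agree on
$$(e_A\mathcal R(A))^{N_GA}\cong e_A^G\mathcal R(G).$$
They are therefore conjugate under $N_GA$. We may thus assume that $G=A$ and that $\gamma,\gamma'$ are surjective.

Two surjections from $\Gamma$ onto $A$ differ by an automorphism, so $\gamma'=\gamma\theta$ for some $\theta\in\mathrm{Aut}(\Gamma)$. Choose a basis of $\mathbb Z_p^{n+1}$ in which $\gamma$ identifies $A_p$ with $\bigoplus_{i=0}^n\mathbb Z/p^{a_i}$, where $0\le a_0\le\dots\le a_n$. Put $m_0=p^{a_0}[A:A_p]$. Then $\gamma$ identifies $\Gamma/m_0\Gamma$ with $A/m_0A$.

Apply Lemma 6.2 to this quotient. It shows that $\gamma$ and $\gamma'$ agree on the prime-to-$p$ part of $\Gamma$, and that the $p$-component $\theta_p$ satisfies $\det\theta_p\equiv1\pmod{p^{a_0}}$. The matrix $\delta=\mathrm{diag}((\det\theta_p)^{-1},1,\dots,1)$ therefore satisfies $\gamma\delta=\gamma$. Hence $\gamma'=\gamma\circ(\delta\theta_p)$, with $\delta\theta_p\in SL_{n+1}(\mathbb Z_p)$. ∎

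## References

- [B+] T. Barthel, M. Hausmann, N. Naumann, T. Nikolaus, J. Noel, N. Stapleton, *The Balmer spectrum of the equivariant homotopy category of a finite abelian group*, Invent. Math. 216 (2019).
- [BCSY] T. Barthel, S. Carmeli, T. Schlank, L. Yanovski, *The chromatic Fourier transform*, Forum Math. Pi 12 (2024).
- [BHLM] R. Burklund, M. Hausmann, I. Levy, L. Meier, *Periodicity in G-spectra*, arXiv:2612.04707.
- [Br] T. Brazelton, *Homotopy Mackey functors of equivariant algebraic K-theory*, arXiv:2102.06724.
- [BS] P. Balmer, B. Sanders, *The spectrum of the equivariant stable homotopy category of a finite group*, Invent. Math. 208 (2017).
- [BSY] R. Burklund, T. Schlank, A. Yuan, *The chromatic Nullstellensatz*, arXiv:2207.09929.
- [CMNN] D. Clausen, A. Mathew, N. Naumann, J. Noel, *Descent and vanishing in chromatic algebraic K-theory via group actions*, Ann. Sci. Éc. Norm. Supér. 57 (2024). Numbering as in arXiv:2011.08233.
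- [CSY] S. Carmeli, T. Schlank, L. Yanovski, *Ambidexterity and height*, Adv. Math. 385 (2021).
- [DM] F. Digne, J. Michel, *Representations of Finite Groups of Lie Type*, Cambridge, 1991.
- [Dr] A. Dress, *Contributions to the theory of induced representations*, in Lecture Notes in Math. 342 (1973).
- [Gl] D. Gluck, *Idempotent formula for the Burnside algebra with applications to the p-subgroup simplicial complex*, Illinois J. Math. 25 (1981).
- [HKR] M. Hopkins, N. Kuhn, D. Ravenel, *Generalized group characters and complex oriented cohomology theories*, J. Amer. Math. Soc. 13 (2000).
- [HL] M. Hopkins, J. Lurie, *Ambidexterity in K(n)-local stable homotopy theory*, preprint, 2013.
- [HS] M. Hopkins, J. Smith, *Nilpotence and stable homotopy theory II*, Ann. of Math. 148 (1998).
- [KL] N. Kuhn, C. Lloyd, *Chromatic fixed point theory and the Balmer spectrum for extraspecial 2-groups*, Amer. J. Math. 146 (2024).
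- [Ku] N. Kuhn, *Tate cohomology and periodic localization of polynomial functors*, Invent. Math. 157 (2004).
- [Ma] A. Mathew, *The Galois group of a stable homotopy theory*, Adv. Math. 291 (2016).
- [May] J. P. May, *The additivity of traces in triangulated categories*, Adv. Math. 163 (2001).
- [MP] S. Mitchell, S. Priddy, *Stable splittings derived from the Steinberg module*, Topology 22 (1983).
- [Ol] R. Oliver, *Fixed-point sets of group actions on finite acyclic complexes*, Comment. Math. Helv. 50 (1975).
- [RSW] M. Ramzi, V. Sosnilo, C. Winges, *Every motive is the motive of a stable ∞-category*, preprint, 2025.
- [RW] D. Ravenel, W. S. Wilson, *The Morava K-theories of Eilenberg–MacLane spaces and the Conner–Floyd conjecture*, Amer. J. Math. 102 (1980).
- [St] M. Strauch, *Geometrically connected components of Lubin–Tate deformation spaces with level structures*, arXiv:math/0611121.
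- [Sw] R. Swan, *Induced representations and projective modules*, Ann. of Math. 71 (1960).
- [Th] R. Thomason, *The classification of triangulated subcategories*, Compositio Math. 105 (1997).
- [Tr] D. Treumann, *Representations of finite groups on modules over K-theory*, with an appendix by A. Mathew, arXiv:1503.02477.
- [TW] J. Thévenaz, P. Webb, *The structure of Mackey functors*, Trans. Amer. Math. Soc. 347 (1995).
- [Yu] A. Yuan, *Examples of chromatic redshift in algebraic K-theory*, arXiv:2111.10837.
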